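# Uniformly Bounded Functions with a Prescribed Gram Matrix: A Solution of Olevskii's Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every positive semidefinite matrix is the Gram matrix of a system of Gaussian variables, but it is much less clear when the functions can be taken uniformly bounded. Olevskii asked in 1975 whether a bound on the operator norm is enough. To our knowledge, existing constructions either lose a factor that grows with the number of functions or reproduce only the off-diagonal entries. We answer the question affirmatively: every positive semidefinite matrix of norm at most one, finite or infinite, is the Gram matrix of functions on $[0,1]$ bounded by $\pi$. The construction combines the Karhunen–Loève (K-L) representation with coordinatewise thresholding, where the thresholds reweight the Gaussian law and leave its linear relations intact. We also obtain bounds that adapt to the variance of each function. For matrices with diagonal at most one and norm at most $\lambda$, the optimal uniform bound is shown to be $\{1+o(1)\}(2\log\lambda)^{1/2}$. The results are applied to orthonormal extensions, multivariate functional data and quadratic maximization.

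## 1 Introduction

Gram matrices describe the second-order structure of a system of functions. They appear as covariance matrices in statistics and as the basic data in the theory of orthogonal series. In both fields one often needs a system that has a given Gram matrix and is also uniformly bounded. This paper concerns the following question of Olevskii (1975); see also Kashin (2022).

> Is there an absolute constant $C$ such that every positive semidefinite matrix $G$ with operator norm at most one can be written as $G_{jk}=\int_0^1 f_jf_k$, for all $j$ and $k$, with $\sup_j\|f_j\|_\infty\le C$?

The question arises from a classical theorem of Schur. Functions on $[0,1]$ extend to an orthonormal system on $[0,2]$ exactly when their Gram matrix $H$ satisfies $H\preceq I$. The added pieces must have Gram matrix $I-H$. Thus the question is whether Schur's extension can preserve uniform boundedness.

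A natural approach is to draw a Gaussian vector with covariance $G$ and to clip its coordinates or replace them by their signs. It meets two obstacles. First, if $G$ is singular, the vector $(f_j(t))_j$ must lie in the range of $G$ for almost every $t$, and a coordinatewise transformation leaves this subspace. Second, one can stay in the subspace by discarding draws with a large coordinate, but a union bound over $n$ coordinates then calls for a threshold of order $(\log n)^{1/2}$.

The known results reflect these obstacles. The bound $O\{(\log n)^{1/2}\}$ for matrices with diagonal at most one follows by duality from Nemirovski, Roos and Terlaky (1999); related rounding arguments are due to Megretski (2001) and Charikar and Wirth (2004). Without an assumption on the operator norm, Kashin and Szarek (2003) showed that no absolute bound exists, even for the off-diagonal entries alone. Alon et al. (2006) found the exact order in that problem. Under Olevskii's assumption, Kashin (2022) obtained a bounded system with the prescribed off-diagonal entries. Freeing the diagonal removes the subspace constraint, and we know of no solution of the original problem.

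Our variance-dependent thresholds draw on the method of Hu and Yao (2020) for sparse functional principal component analysis, which builds on Johnstone and Lu (2009). They link basis coefficients to the K-L representation, and handle high dimensionality by a rule that examines each coefficient through its variance alone. In Theorem 2, each coordinate of a Gaussian K-L expansion receives a threshold determined by its variance, and we bound the change in the whole covariance matrix by one-dimensional quantities. In their rule the threshold involves the logarithm of the number of coefficients. In ours it involves only the ratio of the leading eigenvalue to the variance of the coordinate.

Our contributions are the solution of Olevskii's problem with $C=\pi$, a bound adapted to each variance, and the sharp asymptotic dependence on the operator norm. The tools are classical: Prékopa's theorem, the Cramér–Rao inequality, and the squared-cosine density that minimizes Fisher information on an interval (see Bickel, 1981). We recall that products of such densities have also been used in recent work on vector balancing.

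Section 2 describes the construction and Section 3 states its properties. Section 4 gives applications. The proofs are collected in the Supplementary Material at the end.

## 2 Bounded realization in high dimensions

### 2.1 Gram matrices and the Karhunen–Loève representation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $A\preceq B$ if $B-A$ is positive semidefinite. Matrices are real and indexed by a finite or countable set. An infinite symmetric matrix is positive semidefinite if all its finite principal submatrices are, and its norm is the supremum of their norms.

A *realization* of $G$ is a system of measurable functions $f_j$ on $[0,1]$ with $\int_0^1 f_jf_k=G_{jk}$ for all $j,k$. The following standard reduction lets us work with finite random vectors.

**Proposition 1.** *Let $0\le M_j<\infty$. Suppose that each finite principal submatrix of $G$ equals $E(YY^{\mathrm T})$ for a random vector with $|Y_j|\le M_j$. Then $G$ has a realization with $|f_j|\le M_j$ and $\int_0^1f_j=0$ for all $j$.*

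Let $\Sigma$ be an $n\times n$ positive semidefinite matrix of rank $r\ge1$, with positive eigenvalues $\mu_k$ and orthonormal eigenvectors $u_k$. Put
$$L=(\mu_1^{1/2}u_1,\dots,\mu_r^{1/2}u_r),$$
so that $\Sigma=LL^{\mathrm T}$, and denote the rows of $L$ by $\ell_j^{\mathrm T}$. The K-L representation of $N(0,\Sigma)$ is $LZ$, where the score vector $Z\in\mathbb R^r$ is standard Gaussian. We keep this representation and change only the law of the scores.

### 2.2 Proposed thresholding and construction

For $0\le a<1$, define the taper
$$
w_a(t)=\begin{cases}1,&|t|\le a,\\[2pt] \cos^2\dfrac{\pi(|t|-a)}{2(1-a)},&a<|t|<1,\\[6pt] 0,&|t|\ge1.\end{cases}
$$
It is even and log-concave, and it has a Lipschitz derivative. Given thresholds $M_j>0$, let $Z$ have density
$$
\rho(z)\ \propto\ e^{-|z|^2/2}\prod_{j=1}^n w_a(\ell_j^{\mathrm T}z/M_j),\qquad z\in\mathbb R^r. \tag{1}
$$
We call $Y=LZ$ the *thresholded vector* of $\Sigma$, and set $Y=0$ when $\Sigma=0$. It satisfies $|Y_j|\le M_j$ and lies in the range of $\Sigma$.

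Thresholding removes part of the covariance. The following procedure restores it exactly.

**Algorithm 1.** The input is a finite positive semidefinite matrix $G$ with variances $\sigma_j^2=G_{jj}>0$, a number $\lambda\ge\|G\|$, and a parameter $0<\eta<1$.

(i) *Thresholds.* Set $a=1-\eta$ and
$$
M_j^2=\frac{2\sigma_j^2h_j}{(1-\eta)^2},\qquad h_j=\log\Big(1+\frac{3\lambda}{\eta^3\sigma_j^2}\Big). \tag{2}
$$

(ii) *Eigen-decomposition and thresholding.* Start from $\Sigma_0=G$. For $k\ge0$, let $Y^{(k)}$ be the thresholded vector of $\Sigma_k$, and put
$$\Sigma_{k+1}=\eta^{-1}\big\{\Sigma_k-E(Y^{(k)}Y^{(k)\mathrm T})\big\}.$$

(iii) *Mixing.* Independently draw $N$ with $P(N=k)=(1-\eta)\eta^k$, $k\ge0$, and return $(1-\eta)^{-1/2}Y^{(N)}$.

**Remark 1.** The rule (2) resembles the universal threshold $\sigma(2\log n)^{1/2}$ of Donoho and Johnstone (1994), with $\lambda/\sigma_j^2$ in place of $n$. Repeating an approximation on its remainder is a familiar device. Here it requires the remainder to be positive semidefinite, which Lemma 1 guarantees. The algorithm serves as an existence proof, and we do not analyze its running time.

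## 3 Theoretical Properties

Only one condition is needed.

*Condition 1.* The finite or countably infinite matrix $G$ is positive semidefinite, and $\|G\|\le\lambda$ for some $0<\lambda<\infty$.

We first quantify the covariance lost by thresholding.

**Lemma 1.** *Let $Y$ be the thresholded vector of $\Sigma=LL^{\mathrm T}$. There is a matrix $D=\mathrm{diag}(d_1,\dots,d_n)\succeq0$ such that*
$$
L(I+L^{\mathrm T}DL)^{-1}L^{\mathrm T}\ \preceq\ E(YY^{\mathrm T})\ \preceq\ \Sigma \tag{3}
$$
*and*
$$
d_j\le\frac{\pi^2}{(1-a^2)M_j^2}. \tag{4}
$$
*If $a>0$ and $\Sigma_{jj}\le s_j^2$ for some $s_j>0$, then also*
$$
d_j\le\frac{\pi^2}{2(1-a)^2M_j^2}\Big\{\exp\Big(\frac{a^2M_j^2}{2s_j^2}\Big)-1\Big\}^{-1}. \tag{5}
$$

The bounds on $d_j$ involve neither $n$ nor the dependence between coordinates. The Gaussian vector may satisfy all $n$ constraints only with exponentially small probability, but this probability never enters. The reason is that the other constraints can only make the $j$th coordinate more concentrated around zero.

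**Theorem 1 (Olevskii's problem).** *Under Condition 1, $G$ has a realization with*
$$\|f_j\|_\infty\le\pi\lambda^{1/2}\quad\text{for all } j.$$

Taking $\lambda=1$ answers the question in Section 1. The identity matrix shows that the constant must be at least one. We do not determine its best value in $[1,\pi]$.

**Remark 2.** Theorem 1 also holds for Hermitian matrices and complex functions. If $G=R+\mathrm iS$ with $R,S$ real, apply it to
$$\tfrac12\begin{pmatrix}R&-S\\S&R\end{pmatrix},$$
which is positive semidefinite with norm at most $\lambda/2$. If $(x_j)$ and $(y_j)$ are the two halves of the resulting system, then $f_j=x_j+\mathrm iy_j$ satisfies $\int f_j\bar f_k=G_{jk}$ and $|f_j|\le\pi\lambda^{1/2}$.

**Theorem 2 (Adaptation to the variances).** *Under Condition 1, let $\sigma_j^2=G_{jj}$ and $0<\eta<1$. Then $G$ has a realization by functions of mean zero with*
$$
\|f_j\|_\infty^2\le\frac{2\sigma_j^2}{(1-\eta)^3}\log\Big(1+\frac{3\lambda}{\eta^3\sigma_j^2}\Big)\quad\text{for all }j,
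$$
*where the bound is read as zero if $\sigma_j=0$.*

With $\eta=1/2$, the bound is $16\sigma_j^2\log(1+24\lambda/\sigma_j^2)$. Since $\sigma_j^2\le\lambda$, this gives a second solution of the problem with a larger constant. It also shows that functions of small variance can be given small supremum norms, simultaneously.

Let $C(\lambda)$ be the infimum of all $M$ such that every $G$ satisfying Condition 1 and $G_{jj}\le1$ has a realization bounded by $M$.

**Theorem 3 (Sharp dependence on the norm).** *As $\lambda\to\infty$,*
$$C(\lambda)=\{1+o(1)\}(2\log\lambda)^{1/2}.$$

Thus the leading constant 2 in Theorem 2 cannot be lowered. An $n\times n$ positive semidefinite matrix with diagonal at most one has norm at most $n$. Hence Theorem 3 contains the earlier $O\{(\log n)^{1/2}\}$ bound, and it shows that the growth is governed by the leading eigenvalue.

## 4 Applications

### 4.1 Extension to an orthonormal system

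**Corollary 1.** *Suppose that $g_1,g_2,\dots\in L^2[0,1]$ satisfy $\|\sum_jc_jg_j\|_{L^2}^2\le\sum_jc_j^2$ for all finite sequences $(c_j)$. Then they extend to an orthonormal system on $[0,2]$ that is bounded by $\pi$ on $(1,2]$.*

Indeed, their Gram matrix $H$ satisfies $0\preceq I-H\preceq I$. Realize $I-H$ by Theorem 1 and translate the resulting functions to $(1,2]$. In particular, a uniformly bounded system has a uniformly bounded orthonormal extension whenever it has any orthonormal extension. We make no claim about completeness.

### 4.2 Multivariate functional data

Consider a centered process $(X_1,\dots,X_p)$ with components in $L^2[0,1]$ and energies $V_j=E\|X_j\|_{L^2}^2<\infty$, as in Hu and Yao (2020). Write the univariate K-L expansions as $X_j=\sum_l\sigma_{jl}\xi_{jl}\phi_{jl}$, where the scores $\xi_{jl}$ have unit variance. Let $\kappa$ be the norm of the correlation matrix of all these scores. Its diagonal blocks are identity matrices, so $\kappa\le p$.

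**Corollary 2.** *There is a centered process $(\tilde X_1,\dots,\tilde X_p)$ with the same covariance operator such that, surely,*
$$\|\tilde X_j\|_{L^2}^2\le16\log(1+24\kappa)\,V_j,\qquad j=1,\dots,p.$$

To see this, realize the correlation matrix by Theorem 2 with $\eta=1/2$, regard the functions $f_{jl}$ as random variables, and put $\tilde X_j=\sum_l\sigma_{jl}f_{jl}\phi_{jl}$. Parseval's identity gives the bound. The new process has the same multivariate eigenvalues and eigenfunctions, and the bound is free of $p$ when $\kappa$ is bounded.

### 4.3 Quadratic maximization

Let $A$ be any finite symmetric matrix, with no restriction on its diagonal. Let $G$ satisfy Condition 1 and $G_{jj}\le1$. For any realization $f$ we have $\mathrm{tr}(AG)=\int f^{\mathrm T}Af$, so
$$\mathrm{tr}(AG)\le C(\lambda)^2\max_{y\in[-1,1]^n}y^{\mathrm T}Ay.$$
The gap of the standard semidefinite relaxation is therefore at most logarithmic in the norm of its solution. For the cube, this refines the logarithm of the number of constraints in Nemirovski, Roos and Terlaky (1999).

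## Supplementary Material: Proofs

We use two classical facts.

* **Prékopa's theorem** (Prékopa, 1973). If $F(x,y)$ is log-concave on $\mathbb R^k\times\mathbb R^m$, then $\int F(x,y)\,dy$ is log-concave in $x$.
* **Chebyshev's association inequality.** If $T$ is a real random variable, $b$ is nondecreasing with $b(T)$ integrable, and $g$ is bounded and nonincreasing, then $E\{b(T)g(T)\}\le E\{b(T)\}\,E\{g(T)\}$.

Note also that an even log-concave function on $\mathbb R$ is nonincreasing on $[0,\infty)$.

### S.1 Proof of Proposition 1

The space $\Omega=\prod_j[-M_j,M_j]$ is compact and metrizable. For each $n$, take the given random vector for the first $n$ indices and pad it with zeros. A subsequence of these laws converges weakly to a probability measure $\nu$ on $\Omega$; for a finite index set no limit is needed. Each function $y\mapsto y_jy_k$ is continuous, so $\int y_jy_k\,d\nu=G_{jk}$.

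Averaging $\nu$ with its image under $y\mapsto-y$ preserves these moments and makes the means zero. Every Borel probability measure on a compact metric space is the image of Lebesgue measure on $[0,1]$ under a Borel map. The coordinates of such a map are the required functions. ∎

### S.2 Proof of Lemma 1

Write $W_j(t)=w_a(t/M_j)$. For $|t|<M_j$, put
$$
b_j(t)=\frac{\gamma_j\,1\{|t|\ge aM_j\}}{W_j(t)},\qquad \gamma_j=\frac{\pi^2}{2(1-a)^2M_j^2}.
$$
Direct differentiation gives $b_j=(-\log W_j)''$ almost everywhere on $(-M_j,M_j)$. The function $b_j$ is nondecreasing in $|t|$, and $b_jW_j\le\gamma_j$. Define $d_j=E\,b_j(Y_j)$. This is finite because $\rho$ contains the factor $W_j$.

*Step 1: the lower bound in (3).* Since $L$ has rank $r$, the open polytope
$$\mathcal P=\{z:|\ell_j^{\mathrm T}z|<M_j\text{ for all }j\}$$
is bounded. The density $\rho$ is positive on $\mathcal P$, vanishes elsewhere, and has a Lipschitz gradient on all of $\mathbb R^r$. Integration by parts therefore gives
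$$\int\nabla^2\rho\,dz=0,\qquad \int z(\nabla\rho)^{\mathrm T}dz=-I.$$

On $\mathcal P$ write $\rho=e^{-U}$. Almost everywhere on $\mathcal P$,
$$
\nabla^2\rho=(\nabla U\nabla U^{\mathrm T}-\nabla^2U)\rho,\qquad \nabla^2U=I+\sum_jb_j(\ell_j^{\mathrm T}z)\ell_j\ell_j^{\mathrm T}.
$$
Both $\nabla^2\rho$ and $\rho\nabla^2U$ are bounded, hence so is $\rho\nabla U\nabla U^{\mathrm T}$. The derivatives of $\rho$ vanish almost everywhere outside $\mathcal P$. With $S=\nabla U(Z)$ and $J=I+L^{\mathrm T}DL$, we obtain
$$E(SS^{\mathrm T})=J,\qquad E(ZS^{\mathrm T})=I.$$
Consequently,
$$0\preceq E\{(Z-J^{-1}S)(Z-J^{-1}S)^{\mathrm T}\}=E(ZZ^{\mathrm T})-J^{-1}.$$
Multiplying by $L$ and $L^{\mathrm T}$ proves the lower bound.

*Step 2: the upper bound in (3).* Fix a unit vector $v\in\mathbb R^r$ and integrate (1) over $v^\perp$. The density of $v^{\mathrm T}Z$ is proportional to $e^{-t^2/2}g(t)$, where
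$$g(t)=\int_{v^\perp}e^{-|x|^2/2}\prod_iW_i\{\ell_i^{\mathrm T}(tv+x)\}\,dx.$$
When $r=1$, the integral means evaluation at $x=0$. The function $g$ is bounded and even, and it is log-concave by Prékopa's theorem. It is thus nonincreasing in $|t|$. Chebyshev's inequality, applied to the modulus of a standard normal variable, gives $E(v^{\mathrm T}Z)^2\le1$. Hence $E(ZZ^{\mathrm T})\preceq I$ and $E(YY^{\mathrm T})\preceq\Sigma$.

*Step 3: the bounds on $d_j$.* Suppose first that $\ell_j\ne0$. Repeat Step 2 with $v=\ell_j/|\ell_j|$, taking the factor $W_j$ outside the integral. Since $|\ell_j|^2=\Sigma_{jj}$, the density of $Y_j$ is proportional to
$$W_j(t)\,e^{-t^2/(2\Sigma_{jj})}g_j(t),$$
where $g_j$ is bounded, even and nonincreasing in $|t|$.

For any $s$ with $\Sigma_{jj}\le s^2\le\infty$, this can be written as $W_j(t)e^{-t^2/(2s^2)}\tilde g_j(t)$, where $\tilde g_j$ has the same three properties. Apply Chebyshev's inequality to $|t|$ under the probability density proportional to $W_j(t)e^{-t^2/(2s^2)}$. It yields
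$$
d_j\le\gamma_j\,\frac{\int_{aM_j\le|t|<M_j}e^{-t^2/(2s^2)}\,dt}{\int W_j(t)e^{-t^2/(2s^2)}\,dt}. \tag{6}
$$

For $s=\infty$, the two integrals are $2(1-a)M_j$ and $(1+a)M_j$, which gives (4).

For $s=s_j$ and $a>0$, let $\xi$ be standard normal and put
$$q=P(s_j|\xi|\ge aM_j)\le\exp\{-a^2M_j^2/(2s_j^2)\}.$$
Since $W_j=1$ on $[-aM_j,aM_j]$, the ratio in (6) is at most $q/(1-q)$. This gives (5).

Finally, if $\ell_j=0$, the value of $d_j$ does not affect $L^{\mathrm T}DL$, and we reset it to zero. ∎

### S.3 Proof of Theorem 1

By scaling and Proposition 1, we may assume that $\lambda=1$ and that $G$ is $n\times n$. It suffices to show that $G$ belongs to the compact convex set
$$\mathcal C=\mathrm{conv}\{yy^{\mathrm T}:y\in[-\pi,\pi]^n\}.$$
Suppose it does not. By separation, there is a symmetric matrix $A$ with
$$
\mathrm{tr}(AG)>m:=\max_{y\in[-\pi,\pi]^n}y^{\mathrm T}Ay\ge0.
$$
Let $A_+$ be the positive part of $A$. Since $0\preceq G\preceq I$,
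$$\mathrm{tr}A_+\ge\mathrm{tr}(A_+G)\ge\mathrm{tr}(AG)>m. \tag{7}$$
In particular $A_+\ne0$. Let $\Pi$ be the orthogonal projection onto its range.

For $\tau>0$, apply Lemma 1 with $\Sigma=\tau\Pi$, $a=0$ and $M_j=\pi$. Here $L^{\mathrm T}L=\tau I$, and (4) gives $D\preceq I$. Hence (3) implies
$$E(YY^{\mathrm T})\succeq\frac{\tau}{1+\tau}\,\Pi.$$
The vector $Y$ lies in $[-\pi,\pi]^n$ and in the range of $\Pi$, where $A$ agrees with $A_+$. Therefore
$$m\ge E(Y^{\mathrm T}AY)=E(Y^{\mathrm T}A_+Y)\ge\frac{\tau}{1+\tau}\,\mathrm{tr}A_+.$$
Letting $\tau\to\infty$ contradicts (7). ∎

### S.4 Proof of Theorem 2

If $\sigma_j=0$, the $j$th row of $G$ vanishes and we take $f_j=0$. The claimed bounds are unchanged on passing to a principal submatrix. By Proposition 1, we may thus assume that $G$ is finite with positive diagonal. We analyze Algorithm 1.

Let $0\preceq\Sigma\preceq G$ with $\Sigma\ne0$, and let $Y$ be its thresholded vector with the parameters (2). Then $\Sigma_{jj}\le\sigma_j^2$ and $a^2M_j^2/(2\sigma_j^2)=h_j$. Also $h_j\ge\log4>1$, because $\sigma_j^2\le\lambda$. By (5),
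$$
d_j\le\frac{\pi^2(1-\eta)^2}{4\eta^2\sigma_j^2h_j}\cdot\frac{\eta^3\sigma_j^2}{3\lambda}
=\frac{\pi^2(1-\eta)^2}{12h_j}\cdot\frac{\eta}{\lambda}\le\frac\eta\lambda.
$$

For $J=I+L^{\mathrm T}DL$ we have $I-J^{-1}\preceq J-I$. Together with (3) and $\|\Sigma\|\le\lambda$, this gives
$$
0\preceq\Sigma-E(YY^{\mathrm T})\preceq L(J-I)L^{\mathrm T}=\Sigma D\Sigma\preceq\frac\eta\lambda\Sigma^2\preceq\eta\Sigma.
$$
The outer inequalities also hold when $\Sigma=0$.

By induction, $0\preceq\Sigma_k\preceq G$ for every $k$, so the algorithm is well defined. Telescoping gives
$$G=\sum_{k=0}^{K-1}\eta^kE(Y^{(k)}Y^{(k)\mathrm T})+\eta^K\Sigma_K,$$
and the last term tends to zero as $K\to\infty$. The output of step (iii) therefore has second-moment matrix exactly $G$. The square of its $j$th coordinate is at most $M_j^2/(1-\eta)$, which is the stated bound. ∎

### S.5 Proof of Theorem 3

*Upper bound.* For $c>0$, the function $x\mapsto x\log(1+c/x)$ is increasing. Theorem 2 thus gives
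$$C(\lambda)^2\le2(1-\eta)^{-3}\log(1+3\lambda/\eta^3).$$
Divide by $2\log\lambda$, let $\lambda\to\infty$, and then let $\eta\to0$.

*Lower bound.* We use a standard random covering of the sphere. Fix $0<\eta<1$ and put
$$n=\lfloor\lambda\rfloor,\qquad r=\lceil\log^2n\rceil,\qquad s^2=2(1-\eta)\log n.$$
Let $g_1,\dots,g_n$ be independent standard Gaussian vectors in $\mathbb R^r$. The chi-squared tail bound gives
$$P\Big\{\max_j|g_j|^2>(1+\eta)r\Big\}\le ne^{-\eta^2r/8}\to0.$$

Take a $(1/r)$-net of the unit sphere with at most $(3r)^r$ points. For a standard normal $\xi$ and large $n$, we have $nP(|\xi|\ge s)\ge n^{\eta/2}$. The probability that some net point $x$ has $\max_j|g_j^{\mathrm T}x|<s$ is therefore at most $(3r)^r\exp(-n^{\eta/2})$, which tends to zero.

For large $n$, fix vectors avoiding both events and put $v_j=g_j/\{(1+\eta)r\}^{1/2}$. Then $|v_j|\le1$. Approximating by the net and using $|g_j|\le2r^{1/2}$, we obtain
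$$
\max_j|v_j^{\mathrm T}x|\ge\frac{s-2r^{-1/2}}{\{(1+\eta)r\}^{1/2}}\,|x|\qquad\text{for all }x\in\mathbb R^r. \tag{8}
$$
Let $B$ have rows $v_j^{\mathrm T}$ and put $G=BB^{\mathrm T}$. By (8), $B$ has rank $r$. Moreover $G_{jj}\le1$ and $\|G\|\le\mathrm{tr}\,G\le\lambda$.

Suppose that $f=(f_1,\dots,f_n)^{\mathrm T}$ realizes $G$ with $|f_j|\le M$. For each $b$ with $B^{\mathrm T}b=0$, we have $\int(b^{\mathrm T}f)^2=b^{\mathrm T}Gb=0$. Thus $f(t)=Bx(t)$ almost everywhere, where $x(t)=(B^{\mathrm T}B)^{-1}B^{\mathrm T}f(t)$. It follows that $\int xx^{\mathrm T}=I$, and so $\int|x|^2=r$.

Squaring (8) at $x(t)$ and integrating yields
$$M^2\ge\frac{(s-2r^{-1/2})^2}{1+\eta}.$$
Hence
$$\liminf_{\lambda\to\infty}\frac{C(\lambda)^2}{2\log\lambda}\ge\frac{1-\eta}{1+\eta},$$
and letting $\eta\to0$ completes the proof. ∎
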